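\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\numberwithin{equation}{section}
\begin{document}

\title{Tensor Product Multiplicities in Large Rank\\ with a Bounded Number of Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We obtain an asymptotic formula for the multiplicities in a tensor product of $k$ irreducible representations of $GL_N$, when $N$ tends to infinity and $k$ is at least a constant. The highest weights of the factors have bounded gaps. The formula covers the invariants, the typical components and a macroscopic range of large deviations. We build a complex transport map which removes the oscillations of the character integral, and deduce that the Edgeworth series approximates the logarithm of the multiplicity at a geometric rate, uniformly in the rank. This also gives a deterministic polynomial time approximation algorithm.
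\end{abstract}

\section{Introduction}

This paper determines tensor product multiplicities of $GL_N$ up to a factor $1+o(1)$ when the rank tends to infinity and the number of factors is a large constant. These multiplicities are Littlewood--Richardson coefficients. Computing such coefficients exactly is $\#P$-complete \cite{Nar}, and their size is poorly understood (see the survey \cite{Pan}).

For a fixed group and a growing number of factors, the problem was solved by P. Biane \cite{Bi93} in the central limit region. T. Tate and S. Zelditch \cite{TZ} treated larger deviations, and further results are in \cite{ST,PR,Fei}. The error terms in these works are not controlled in the rank.

For a bounded number of factors and a growing rank, the known results are much coarser. The highest weight of a random component obeys a law of large numbers \cite{Bi95,BG15,CNS} and has Gaussian global fluctuations \cite{BG18}. The multiplicities are of size $e^{O(N^2)}$. S. Belinschi, A. Guionnet and J. Huang \cite{BGH} obtained large deviation bounds for them, and H. Narayanan and S. Sheffield \cite{NS} studied the continuous analogue. These estimates have precision $e^{o(N^2)}$. To our knowledge, sharp asymptotics in large rank were available only in exactly solvable cases, such as powers of the defining representation \cite{PS}.

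Here we reach relative error $N^{-A}$ for every $A$, with a number of factors that does not depend on $N$. The rest of this section sets up the notation and states the results. Section 2 evaluates a class of oscillatory matrix integrals by transport. Section 3 contains the estimates on characters, and Section 4 combines the two. The main results are Theorem \ref{main} and Corollaries \ref{gas} and \ref{algo}.

\medskip
For a signature $\lambda=(\lambda_1\geq\dots\geq\lambda_N)\in\mathbb Z^N$, let $V_\lambda$ be the irreducible representation of $GL_N$ with highest weight $\lambda$, $d_\lambda$ its dimension and $s_\lambda$ its character. We study the integers $c_\nu$ in
\[
V_{\lambda^1}\otimes\dots\otimes V_{\lambda^k}=\bigoplus_\nu V_\nu^{\oplus c_\nu}.
\]
An integer $g\geq2$ is fixed throughout, and the factors are subject to two conditions.

\begin{hyp}\label{hyp}
Each of the signatures $\lambda=\lambda^1,\dots,\lambda^k$ satisfies
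\begin{itemize}
\item $\lambda_j-\lambda_{j+1}\leq g-1$ for $1\leq j<N$,
\item $\lambda_1-\lambda_N\geq N/g$.
\end{itemize}
\end{hyp}

\noindent For instance $\lambda_j=\lfloor Nf(j/N)\rfloor$ is allowed, for suitable $g$ and large $N$, if $f$ is Lipschitz, nonincreasing and not constant. The factors may all be different.

\medskip
\noindent\textbf{Notations}
\begin{itemize}
\item $|\lambda|=\sum_j\lambda_j$, $\bar\lambda=|\lambda|/N$ and $\ell(\lambda)_j=\lambda_j-\bar\lambda+\frac{N+1}{2}-j$. We put $\ell^a=\ell(\lambda^a)$, $n=\ell(\nu)$ and $\rho=\ell(0)$.
\item $|x|_1,|x|_2,|x|_\infty$ are the usual norms of a vector, and $\Delta(x)=\prod_{i<j}(x_i-x_j)$.
\item For $N\times N$ matrices, $\norm{\cdot}$ is the operator norm, $\norm{\cdot}_1$ the trace norm and $\tr=N^{-1}\Tr$. Vectors are identified with diagonal matrices. A symmetric function is evaluated at a matrix through its eigenvalues.
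\item $I_\ell(T)=\int_{U(N)}e^{\Tr(TU\ell U^*)}dU$ is the spherical integral.
\item $\Theta=\sum_{a=1}^k\log I_{\ell^a}-(k-1)\log I_\rho$, and $\Theta_d$ is the homogeneous part of degree $d$ of its Taylor series at $0$.
\item $\Sigma=\big(\sum_a|\ell^a|_2^2-(k-1)|\rho|_2^2\big)/(N^2-1)$. It is of order $kN$.
\item $C$ and $c$ are positive constants that may change from line to line. Unless otherwise stated they depend only on $g$, as do the constants in $O(\cdot)$.
\end{itemize}

The polynomials $\Theta_d$ are explicit, by the classical expansion
\begin{equation}\label{charexp}
I_\ell(T)=\sum_{\pi}\frac{s_\pi(\ell)\,s_\pi(T)}{\prod_{(i,j)\in\pi}(N+j-i)}
\end{equation}
over the partitions $\pi$ with at most $N$ rows. Let $G$ be a Hermitian matrix with density proportional to $e^{-\Sigma\Tr G^2/2}$. The \emph{Edgeworth coefficients} $\cE_j$ are defined by the identity of formal power series
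\begin{equation}\label{edge}
\sum_{j\geq1}\cE_j(n)s^j=\log\E\exp\Big(\sum_{d\geq3}s^{d-2}\,\Theta_d\big(\Sigma^{-1}n+iG\big)\Big).
\end{equation}
Each $\cE_j$ is a finite sum of Gaussian moments, and is a real symmetric polynomial in $n$. The first one is
\[
\cE_1(n)=\frac{N\,\sum_{a}\Tr(\ell^a)^3\ \Tr n^3}{3(N^2-1)(N^2-4)\Sigma^3}.
\]

\begin{thm}\label{main}
There are $\varepsilon_0,c,C,N_0>0$, depending only on $g$, with the following property. Let $N\geq N_0$, assume Hypothesis \ref{hyp}, and let $\nu$ be any signature such that $|\nu|=\sum_a|\lambda^a|$ and
\begin{equation}\label{range}
\varepsilon:=\frac1{\sqrt k}+\frac{|n|_\infty}{kN}\leq\varepsilon_0 .
\end{equation}
Put $L=kN\varepsilon^2$, so that $L\geq N$. Then $c_\nu>0$ and, for every integer $0\leq J\leq cL/\log L$,
\begin{equation}\label{formula}
c_\nu=\frac{\sqrt N\,\Delta(n)\prod_ad_{\lambda^a}}{(2\pi)^{(N-1)/2}\,\Sigma^{(N^2-1)/2}}\,
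\exp\Big(-\frac{|n|_2^2}{2\Sigma}+\sum_{j=1}^J\cE_j(n)+R_J\Big),
\end{equation}
where
\[
|R_J|\leq CNL\,(C\varepsilon)^{J+1}+Ce^{-cL}.
\]
\end{thm}

\noindent We choose $\varepsilon_0$ so that $C\varepsilon_0\leq1/2$. For a fixed $k$, it then suffices to take $J=\lceil(A+2)\log_2N\rceil$ to get a relative error $O(N^{-A})$. The term $J=0$ is the Gaussian approximation familiar from fixed rank.

No regularity is asked of $\nu$. One may take $\nu$ constant, which counts the $SL_N$-invariants. Since $c_\nu\neq0$ forces $|n|_\infty\leq gkN$, the bound on $n$ in (\ref{range}) is optimal up to the value of the constant. The lower bound on $k$ is large and we do not make it explicit. In particular the case of two factors is not covered.

The first consequence concerns a random component, chosen with probability $\mathbb P(\nu)=c_\nu d_\nu/\prod_ad_{\lambda^a}$. Its highest weight forms a discrete log-gas.

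\begin{cor}\label{gas}
There is $k_0=k_0(g)$ such that the following holds for fixed $k\geq k_0$ and $A>0$, with $J=\lceil(A+2)\log_2N\rceil$. Under Hypothesis \ref{hyp}, the law $\mathbb P$ is at total variation distance $O_{g,k,A}(N^{-A})$ from the probability measure on $\{\nu:|\nu|=\sum_a|\lambda^a|\}$ proportional to
\[
\Delta(n)^2\exp\Big(-\frac{|n|_2^2}{2\Sigma}+\sum_{j=1}^J\cE_j(n)\Big)\mathbf 1_{|n|_\infty\leq\varepsilon_0kN/2}.
\]
\end{cor}

\noindent The second consequence is algorithmic.

\begin{cor}\label{algo}
Fix $g$. A deterministic algorithm, given data as in Theorem \ref{main} with $\lambda^a_N=0$ and given $\eta\in[e^{-\sqrt N},1]$, computes $c_\nu$ with relative error at most $\eta$ in time polynomial in $N$, $k$ and $1/\eta$.
\end{cor}

The difficulty is that for bounded $k$ the Weyl integral giving $c_\nu$ can be smaller than the integral of its absolute value by a factor $e^{-cN^2}$. We write it as a Hermitian matrix integral and move the domain into the space of complex matrices, along a map which carries the integrand to a Gaussian density up to a small error.

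For positive measures, changes of variables that cancel the linear part of the fluctuations are the approximate transport maps of \cite{Shc,BFG,Bek}. Our fixed point equation in noncommutative series is modelled on the free transport of A. Guionnet and D. Shlyakhtenko \cite{GS}. Complex potentials have been studied by contour deformation in \cite{GKL}, and the absence of zeros of spherical integrals at small coupling in \cite{Nov}. We pass from the absence of zeros to a truncated series as in A. Barvinok's method \cite{Bar}. No theorem from these works is needed in the proofs.

\section{Oscillatory Matrix Integrals}

\subsection{The setting}

Let $\mathcal K=\{z\in\mathbb C:|z|\leq4\}\cup\mathbb R$. We call a symmetric function $F$ on $\mathcal K^N$ \emph{piecewise holomorphic} if it is a finite sum of terms $f(z)\prod_j\mathbf 1_{A_j}(z_j)$. Here each $A_j$ is either the disc $\{|z|\leq4\}$ or a bounded real interval disjoint from it, and $f$ is holomorphic on a polydisc containing the closure of $\prod_jA_j$. For $\Lambda>0$ and a Hermitian matrix $B$ we consider the ratio of integrals over Hermitian matrices
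\[
\cI(F)=\frac{\int F(X)\,e^{-i\Lambda\Tr XB}\,dX}{\int e^{-\Lambda\Tr X^2/2}\,dX}.
\]
In this section we fix $c_*\in(0,1/2]$. The constants depend only on $c_*$, and $\kappa>0$ is small enough in terms of $c_*$.

\begin{hyp}\label{hypF}
The function $F$ is piecewise holomorphic, and
\begin{itemize}
\item[(i)] $\Lambda\geq N/\kappa$ and $\norm B\leq\kappa$.
\item[(ii)] For $|z|_\infty\leq4$ we have $F(z)=\exp\big(-\frac\Lambda2\sum_jz_j^2+\Psi(z)\big)$, where $\Psi$ is symmetric and holomorphic on $\{|z|_\infty<100\}$, and $|\Psi|\leq\kappa\Lambda N$ there.
\item[(iii)] If $y_1,\dots,y_m$ are real with $|y_b|>4$, and $z\in\mathbb C^{N-m}$ with $|z|_\infty\leq4$, then
\[
|F(y,z)|\leq e^{-c_*\Lambda|y|_2^2}\,|F(0,z)|.
\]
\end{itemize}
\end{hyp}

Let $G$ now have density proportional to $e^{-\Lambda\Tr G^2/2}$. By (i) and the standard bound on the norm of a GUE matrix \cite{AGZ},
\begin{equation}\label{tail}
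\mathbb P(\norm G>t)\leq e^{-c\Lambda t^2}\qquad(t\geq1).
\end{equation}
The aim of the section is the following result.

\begin{prop}\label{matrix}
Assume Hypothesis \ref{hypF}. Suppose that $\Psi$ vanishes to order three at $0$ and that, for some $S\geq2$, it is holomorphic and bounded by $\kappa\Lambda NS^2$ on $\{|z|_\infty<100S\}$. Put $\Psi_s(z)=s^{-2}\Psi(sz)$, and define $\cE_j$ by the formal identity $\sum_j\cE_js^j=\log\E\,e^{\Psi_s(G-iB)}$. Then $|\cI(F)|\geq e^{-C\Lambda N}$, and for $0\leq J\leq c\Lambda/\log\Lambda$,
\[
\cI(F)=\exp\Big(-\frac\Lambda2\Tr B^2+\sum_{j=1}^J\cE_j+O\big(\Lambda NS^{-J-1}+e^{-c\Lambda}\big)\Big).
\]
\end{prop}

We first show that a symmetric function is a regular function of the empirical moments, with bounds independent of $N$. For a sequence $\mu=(\mu_p)_{p\geq1}$ put $\norm\mu_{(R)}=\sum_p|\mu_p|R^{-p}$. For $z\in\mathbb C^N$ put $\mu_p(z)=N^{-1}\sum_jz_j^p$.

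\begin{lem}\label{moments}
Let $f$ be symmetric, holomorphic and bounded by $A$ on $\{|z|_\infty<10R\}$. There is a holomorphic function $\hat f$ on $\{\norm\mu_{(R)}<2\}$, bounded by $A$, such that $f(z)=\hat f(\mu(z))$ for $|z|_\infty\leq R/2$. For $\mu,\mu'$ in the closed unit ball,
\[
\norm{D\hat f(\mu)}\leq A,\qquad|\hat f(\mu')-\hat f(\mu)-D\hat f(\mu)(\mu'-\mu)|\leq A\norm{\mu'-\mu}_{(R)}^2 .
\]
In particular $|f(z)-f(z')|\leq\frac{4A}{NR}|z-z'|_1$ when $|z|_\infty,|z'|_\infty\leq R/2$.
\end{lem}

\begin{proof}
By scaling we may take $R=1$. For $\norm\mu_{(1)}<2$ and $|v|\geq1$ let
\[
E(v)=v^N\exp\Big(-N\sum_p\frac{\mu_p}{p\,v^{p}}\Big),
\]
and let $\Pi$ be the polynomial part of its Laurent series. The Laurent coefficients are bounded by $e^{2N}$. Hence on $|v|=10$,
\[
|E-\Pi|\leq e^{2N}<(10e^{-1/5})^N\leq|E|.
\]
As $E$ winds $N$ times on this circle, the $N$ roots of $\Pi$ lie inside it. Let $\hat f(\mu)$ be the value of $f$ at these roots. It is holomorphic in the coefficients of $\Pi$, which are polynomials in $\mu_1,\dots,\mu_N$. If $\mu=\mu(z)$ with $|z|_\infty\leq1/2$, then $\norm\mu_{(1)}\leq1$ and $E(v)=\prod_j(v-z_j)$. The bounds follow from Cauchy's inequalities and $\sum_pp2^{1-p}=4$.
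\end{proof}

\subsection{Deforming the domain of integration}

Our maps are power series $u=\sum_wu_ww$ in two noncommuting letters $x$ and $b$. Let $d(w)$ be the number of letters $x$ in the word $w$, and put $\norm u_R=\sum_w|u_w|R^{d(w)}$. We write $u(X)$ for the value at $x=X$, $b=B/\kappa$. Let
\[
\partial u=\sum_wu_w\sum_{w=w_1xw_2}w_1\otimes w_2 .
\]
We let $A_1\otimes A_2$ act on matrices by $E\mapsto A_1EA_2$, and multiply tensors accordingly. Then $\partial u(X)$ is the differential of $u$ at $X$, and the operator $A_1\otimes A_2$ has trace $\Tr A_1\Tr A_2$. Give $w_1\otimes w_2$ the weight $R_1^{d(w_1)}R_2^{d(w_2)}$. The resulting $\ell^1$ norms $\norm\cdot_{R_1,R_2}$ are submultiplicative, and summing a geometric series gives
\begin{equation}\label{deriv}
\norm{\partial u}_{4,2}\leq\tfrac12\norm u_4,\qquad\norm{\partial u}_{2,4}\leq\tfrac12\norm u_4 .
\end{equation}
For $\norm X\leq1$ we set $Z=X+u(X)$ and
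\begin{equation}\label{Omega}
\Omega_u(X)=F(Z)\,e^{-i\Lambda\Tr ZB}\det DZ(X).
\end{equation}
Differentials are always extended complex linearly to all $N\times N$ matrices.

\begin{lem}\label{deform}
Assume Hypothesis \ref{hypF} and $\norm u_4\leq\sqrt\kappa$. Then
\[
\Big|\int F(X)e^{-i\Lambda\Tr XB}dX-\int_{\norm X\leq1}\Omega_u\,dX\Big|\leq e^{-c\Lambda}\int_{\norm X\leq1}|\Omega_u|\,dX .
\]
\end{lem}

\begin{proof}
Let $p:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We extend $Z$ to all Hermitian matrices by
\[
Z=X+U,\qquad U=P\,u(XP)\,P,\qquad P=p(X),
\]
and keep the definition (\ref{Omega}). The matrix $Z$ is block diagonal for the spectral subspaces of $X$ corresponding to $(-2,2)$ and to its complement. The first block has norm at most $3$. The second is the same as for $X$, and so has real eigenvalues.

\medskip\noindent\emph{Step 1: the integral is unchanged.} We claim that
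\begin{equation}\label{stokes}
\int F(X)e^{-i\Lambda\Tr XB}dX=\int\Omega_u(X)\,dX .
\end{equation}
Choose $T>4$ so that $F$ vanishes as soon as one variable has modulus larger than $T$. Multiply $U$ by a smooth compactly supported scalar cutoff with values in $[0,1]$, equal to $1$ near $\{\norm X\leq T\}$. This does not change $\Omega_u$. Restrict both integrals to a large ball containing the support of the cutoff.

If $F$ is replaced by a symmetric polynomial, the identity is Stokes' formula for a holomorphic form of top degree. All the eigenvalues involved lie in a compact set $\{|z|\leq3\}\cup[-T',T']$, whose complement is connected. By Mergelyan's theorem, each $\mathbf 1_{A_j}$ is a bounded pointwise limit of polynomials on this set. The functions $f$ are uniform limits of their Taylor polynomials on $\prod_jA_j$. Symmetrization and dominated convergence give (\ref{stokes}).

\medskip\noindent\emph{Step 2: a pointwise comparison.} Suppose that $X$ has $m\geq1$ eigenvalues $x_1,\dots,x_m$ outside $[-1,1]$, and none at $\pm1$. Let $h=\sqrt{c_*}/2$. Let $X'$ have the same eigenvectors as $X$, with these $m$ eigenvalues replaced by arbitrary $x'_1,\dots,x_m'\in[-h,h]$. Write $Z'=X'+U'$ with $U'=u(X')$. We show that
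\begin{equation}\label{compare}
|\Omega_u(X)|\leq\exp\Big(-\frac{c_*\Lambda}2\sum_{b=1}^mx_b^2\Big)\,|\Omega_u(X')| .
\end{equation}

Let $X^\circ$ be obtained from $X$ by replacing the eigenvalues of modulus larger than $4$ by $0$, and let $Z^\circ=X^\circ+U$. By (iii),
\[
|F(Z)|\leq\exp\Big(-c_*\Lambda\sum_{|x_b|>4}x_b^2\Big)|F(Z^\circ)|.
\]
The matrices $P-1$, $XP-X'$ and $X^\circ-X'$ have rank at most $m$ and bounded norm. Expanding differences of words, we get
\[
\norm U,\norm{U'}\leq\sqrt\kappa,\qquad\norm{U-U'}_1\leq C\sqrt\kappa\,m,\qquad\norm{Z^\circ-Z'}_1\leq Cm .
\]
Therefore
\[
\Tr(Z^\circ)^2-\Tr(Z')^2=\sum_{|x_b|\leq4}x_b^2-\sum_b(x_b')^2+O(\sqrt\kappa\,m).
\]
Both $Z^\circ$ and $Z'$ have norm at most $4$, so $|\tr(Z^\circ)^p-\tr(Z')^p|\leq Cp4^pm/N$. Lemma \ref{moments} with $R=10$ gives $|\Psi(Z^\circ)-\Psi(Z')|\leq C\kappa\Lambda m$. Since $\Tr XB$ and $\Tr X'B$ are real, the moduli of the factors $e^{-i\Lambda\Tr ZB}$ and $e^{-i\Lambda\Tr Z'B}$ have ratio at most $e^{C\kappa\Lambda m}$.

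It remains to compare the Jacobians $\det(1+D)$ and $\det(1+D')$, where $D=DU(X)$ and $D'=\partial u(X')$. A Lipschitz function of a Hermitian matrix is Lipschitz for the Hilbert--Schmidt norm, with the same constant. Hence $D$ and $D'$ have operator norm at most $C\sqrt\kappa\leq1/2$. Let $Q$ be the spectral projection of $X$ on $(-1,1)$. The space of matrices $E=QEQ$ has codimension at most $2mN$. On this space the differential of $P$ vanishes and that of $XP$ is the identity, so $D$ agrees there with $(P\otimes P)\,\partial u(XP)$.

The trace norm of $A_1\otimes A_2$ is $\norm{A_1}_1\norm{A_2}_1\leq N\norm{A_1}_1\norm{A_2}$. Expanding differences of words again, we find that $(P\otimes P)\partial u(XP)-D'$ has trace norm at most $CmN$. The same is then true of $D-D'$, and
\[
|\det(1+D)|\leq e^{CmN}|\det(1+D')|.
\]
Altogether, the logarithm of $|\Omega_u(X)/\Omega_u(X')|$ is at most
\[
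-c_*\Lambda\sum_bx_b^2+m\Lambda\big(h^2/2+C\sqrt\kappa+CN/\Lambda\big).
\]
As $x_b^2>1$ and $N/\Lambda\leq\kappa$, this proves (\ref{compare}).

\medskip\noindent\emph{Step 3: integration.} Let $x$ and $x'$ be the full spectra of $X$ and $X'$, and let $x^{\rm in}$ be their $N-m$ common eigenvalues. We have
\[
\Delta(x)^2\leq\Delta(x^{\rm in})^2\prod_b(2|x_b|)^{2N}.
\]
For every real $a$, the mean of $\log|t-a|$ over $t\in[-h,h]$ is at least $\log(h/e)$. By Jensen's inequality, the mean of $\Delta(x')^2$ over $x'_1,\dots,x_m'$ is at least $(h/e)^{2mN}\Delta(x^{\rm in})^2$. Integrate (\ref{compare}) over eigenvalues and eigenvectors. The matrices with $m$ eigenvalues outside $[-1,1]$ contribute to $\int|\Omega_u|$ at most
\[
\binom Nm\Big(\frac1{2h}\int_{|t|>1}\Big(\frac{2e|t|}h\Big)^{2N}e^{-c_*\Lambda t^2/2}dt\Big)^m\int_{\norm X\leq1}|\Omega_u|\,dX .
\]
By (i), the prefactor is at most $e^{-mc_*\Lambda/4}$. We sum over $m\geq1$ and use (\ref{stokes}).
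\end{proof}

\subsection{Constructing the transport map}

We now choose $u$ so that $\Omega_u$ is nearly Gaussian. Let $\E_1$ be the expectation for $G$ conditioned on $\norm G\leq1$.

\begin{lem}\label{transport}
Assume (i) and (ii). There are a series $u$ with $\norm u_4\leq\sqrt\kappa$ and a number $\Gamma$ with $|\Gamma|\leq C\Lambda N$, both depending only on $\Lambda,B,\Psi$, such that for $\norm X\leq1$
\[
\Omega_u(X)=\exp\Big(-\frac\Lambda2\Tr X^2+\Gamma+\cR(X)\Big),\qquad\E_1e^{|\cR|}\leq\frac32 .
\]
\end{lem}

\begin{proof}
Define the linear functionals
\[
\tau(w)=\E_1\tr w(G),\qquad M(w)=\tr w(X)-\tau(w).
\]
Then $|\tau(w)|\leq1$ for every word. The functional $M$ is invariant under cyclic rotations of words and vanishes on words without the letter $x$.

Put $\zeta=x+u$ and $\mathcal L_u=\log(1\otimes1+\partial u)$. Put $\psi=\hat\Psi/(\Lambda N)$, where $\hat\Psi$ is given by Lemma \ref{moments} with $R=10$, so that $|\psi|\leq\kappa$. Since $\log\det DZ=N^2(\tr\otimes\tr)\mathcal L_u$, we have
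\begin{multline}\label{exponent}
\log\Omega_u+\frac\Lambda2\Tr X^2=\Lambda N\Big[\tr\Big(-xu-\frac{u^2}2-i\kappa\zeta b\Big)\\
+\frac N\Lambda(\tr\otimes\tr)\mathcal L_u+\psi\big((\tr\zeta^p)_p\big)\Big].
\end{multline}
Substitute $\tr=\tau+M$ and let $\mu^u=(\tau(\zeta^p))_p$. The constant term $\Gamma$ is $O(\Lambda N)$. The term linear in $M$ is $\Lambda N\,M(W_u-xu)$, where
\[
W_u=-\frac{u^2}2-i\kappa\zeta b+\frac N\Lambda(1\otimes\tau+\tau\otimes1)\mathcal L_u+\sum_{p\geq1}\partial_p\psi(\mu^u)\,\zeta^p .
\]
Let $\mathcal D$ be the linear map which sends words without $x$ to $0$, and sends $w_1xw_2$, where $w_1$ contains no $x$, to $w_2w_1$. Then $M(x\mathcal DW)=M(W)$ and $\norm{\mathcal DW}_4\leq\norm W_4$. So the linear term vanishes if
\begin{equation}\label{fixed}
u=\mathcal DW_u .
\end{equation}

For $\norm u_4<\sqrt\kappa$ we have $\norm\zeta_4\leq5$. Hence $\norm{\mu^u}_{(10)}\leq1$ and $|\partial_p\psi(\mu^u)|\leq\kappa10^{-p}$. Together with (\ref{deriv}) and (i), this shows that $u\mapsto\mathcal DW_u$ is holomorphic on this ball, with values of norm at most $C\kappa$. By Cauchy's inequality it is $C\sqrt\kappa$-Lipschitz on the closed ball of radius $\sqrt\kappa/2$, which it maps into itself. Thus (\ref{fixed}) has a solution in this ball.

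For this solution, what is left in (\ref{exponent}) is $\cR=N^2(M\otimes M)\mathcal L_u+\cR'$. By Lemma \ref{moments},
\[
|\cR'|\leq\kappa\Lambda N\Big(\sum_p10^{-p}|M(\zeta^p)|\Big)^2 .
\]
For $d(w)\geq1$ put $\xi_w=\sqrt{\Lambda N}\,|M(w)|/d(w)$. We use $d(w)\leq2^{d(w)}$, $\norm{\mathcal L_u}_{2,2}\leq1$ and $\sum_p10^{-p}\norm{\zeta^p}_4\leq1$. The Cauchy--Schwarz inequality then gives deterministic weights $q_w\geq0$ with
\[
|\cR|\leq\sum_wq_w\xi_w^2,\qquad q:=\sum_wq_w\leq C\kappa .
\]
On the convex set $\{\norm X\leq1\}$, the function $\tr w(X)$ is $d(w)/\sqrt N$-Lipschitz for the Hilbert--Schmidt norm. A Gaussian measure of precision $\Lambda$ conditioned on a convex set satisfies $\E_1e^{t(f-\E_1f)}\leq e^{t^2/2\Lambda}$ for real $1$-Lipschitz $f$ (see \cite{BL}). Applying this to real and imaginary parts, we get $\E_1e^{\xi_w^2/8}\leq2$. Two applications of Jensen's inequality give $\E_1e^{|\cR|}\leq2^{8q}\leq3/2$.
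\end{proof}

\subsection{From transport to the expansion}

\begin{proof}[Proof of Proposition \ref{matrix}]
Lemma \ref{transport} gives $|\E_1e^\cR-1|\leq1/2$. Hence, by Lemma \ref{deform}, every $F$ satisfying Hypothesis \ref{hypF} obeys
\begin{equation}\label{nonzero}
\cI(F)=e^\Gamma\,\E_1[e^\cR]\,\big(1+O(e^{-c\Lambda})\big)\neq0,\qquad\big|\log|\cI(F)|\big|\leq C\Lambda N .
\end{equation}
The main term depends only on $\Lambda,B,\Psi$.

By Schwarz's lemma, $|\Psi_s|\leq\kappa\Lambda N|s|/S$ on $\{|z|_\infty<100\}$ for $|s|<S$. So
\[
F_s(z)=\exp\Big(-\frac\Lambda2\sum_jz_j^2+\Psi_s(z)\Big)\mathbf 1_{|z|_\infty\leq4}
\]
satisfies Hypothesis \ref{hypF}, and $\cI(F)=\cI(F_1)(1+O(e^{-c\Lambda}))$. The function $Y(s)=e^{\Lambda\Tr B^2/2}\,\cI(F_s)$ is holomorphic on $\{|s|<S\}$ and has no zero there, by (\ref{nonzero}). Write $\log Y=\sum_jy_js^j$. The bound on $\log|Y|$ and the Borel--Carath\'eodory inequality give
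\begin{equation}\label{BC}
|y_j|\leq C\Lambda NS^{-j}\qquad(j\geq1).
\end{equation}

We now compare $y_j$ with $\cE_j$. Let $s_1=1/(\Lambda N)$. For $|s|\leq s_1$ we have $|\Psi_s|\leq1$. Lemma \ref{deform} with $u=-i\kappa b$, that is $Z=X-iB$, yields
\[
Y(s)=\E\big[e^{\Psi_s(G-iB)}\mathbf 1_{\norm G\leq1}\big]+O(e^{-c\Lambda}).
\]
The coefficient $Q_j$ of $s^j$ in $e^{\Psi_s}$ is a symmetric polynomial of degree at most $3j$. It is bounded by $es_1^{-j}$ on $\{|z|_\infty<100\}$, and hence by $es_1^{-j}\max(1,|z|_\infty/100)^{3j}$ everywhere. By (\ref{tail}), for $j\leq c\Lambda$ the coefficient of $s^j$ in $Y$ equals
\[
\E\,Q_j(G-iB)+O(e^{-c\Lambda}s_1^{-j}).
\]
Truncate $Y$ and $\sum_js^j\,\E\,Q_j(G-iB)$ at order $J$. On a disc $|s|\leq cs_1$, the two polynomials are within $1/2$ of $1$ and within $O(e^{-c\Lambda})$ of each other. Cauchy's inequality for their logarithms gives $y_0=O(e^{-c\Lambda})$ and
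\[
|y_j-\cE_j|\leq Ce^{-c\Lambda}(C\Lambda N)^j\qquad(1\leq j\leq J).
\]
Since $N\leq\Lambda$, these errors sum to $O(e^{-c\Lambda/2})$ when $J\leq c'\Lambda/\log\Lambda$ with $c'$ small. We conclude by evaluating $\log Y$ at $s=1$ and using (\ref{BC}) for $j>J$.
\end{proof}

\section{Estimates on Characters}

In this section $\lambda$ is one signature satisfying Hypothesis \ref{hyp}, and $N$ is large in terms of $g$. For $\theta\in\mathbb C^N$ let
\[
\chi_\lambda(\theta)=d_\lambda^{-1}\,e^{-i\bar\lambda\sum_j\theta_j}\,s_\lambda(e^{i\theta_1},\dots,e^{i\theta_N}).
\]
This does not change if a constant is added to $\lambda$, so we assume $\lambda_N=0$ and write $\chi=\chi_\lambda$. For any signature, the formulas of Weyl and Harish-Chandra give
\begin{equation}\label{kirillov}
\chi_\lambda(\theta)\,j(\theta)=I_{\ell(\lambda)}(i\theta),\qquad j(\theta)=I_\rho(i\theta)=\prod_{a<b}\frac{\sin((\theta_a-\theta_b)/2)}{(\theta_a-\theta_b)/2}.
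\end{equation}
We refer to \cite{Mac} for the branching rules used below.

\subsection{Near the identity}

The first lemma gives a zero-free sector whose opening does not depend on $N$. Its proof is a complex form of Descartes' rule of signs, of the kind developed by I. J. Schoenberg \cite{Sch}.

\begin{lem}\label{sector}
If $z_1,\dots,z_N$ are nonzero and $|\arg z_j|<\pi/(2g)$ for all $j$, then $s_\lambda(z)\neq0$.
\end{lem}

\begin{proof}
Let $l_j=\lambda_j+N-j$, so that $s_\lambda(z)=\det(z_i^{l_j})/\Delta(z)$. If $s_\lambda(z)=0$, some nonzero polynomial $\Pi(v)=\sum_jc_jv^{l_j}$ vanishes at $z_1,\dots,z_N$, counted with multiplicity. Choose $\alpha<\pi/(2g)$ with $|\arg z_j|<\alpha$ for all $j$. After a small perturbation of the $c_j$, they are all nonzero, $\Pi$ has no zero on the rays $\arg v=\pm\alpha$, and it still has at least $N$ zeros between them. By the argument principle, the number of these zeros is at most
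\[
\frac1{2\pi}\big(2\alpha(l_1-l_N)+V_++V_-\big),
\]
where $V_\pm$ is the total variation of $\arg\Pi$ along the ray $\arg v=\pm\alpha$.

Let $b_j=c_je^{\pm i\alpha l_j}$. Then $V_\pm$ is the integral over $\gamma\in[0,\pi]$ of the number of positive zeros of $t\mapsto\sum_j\operatorname{Im}(e^{-i\gamma}b_j)t^{l_j}$. By Descartes' rule, $V_\pm\leq\sum_jD_j^\pm$, where $D_j^\pm\in[0,\pi]$ is the angle between $b_j$ and $b_{j+1}$.

Put $a_j=\alpha(l_j-l_{j+1})<\pi/2$. The sum $2a_j+D_j^++D_j^-$ is the sum of the mutual distances of the three points $a_j$, $-a_j$ and $\arg(c_j/c_{j+1})$ in $\mathbb R/2\pi\mathbb Z$. It is therefore at most $2\pi$. Summing over $j<N$ we find at most $N-1$ zeros, a contradiction.
\end{proof}

Thus $f=\log\chi$ is holomorphic for $|\theta|_\infty<\pi/(2g)$. As a function of $e^{i\theta_j}$, $s_\lambda$ is a polynomial of degree at most $gN$ with no zero in the sector. Taking its logarithmic derivative, we get
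\begin{equation}\label{grad}
|\partial_jf(\theta)|\leq CN\qquad\text{for }|\theta|_\infty\leq\pi/(4g).
\end{equation}
By (\ref{kirillov}) and (\ref{charexp}),
\begin{equation}\label{taylor}
f(\theta)=-\frac{\sigma^2}2\Big(\sum_j\theta_j^2-\frac1N\Big(\sum_j\theta_j\Big)^2\Big)+f_3(\theta),\qquad\sigma^2=\frac{|\ell(\lambda)|_2^2-|\rho|_2^2}{N^2-1},
\end{equation}
where $f_3$ vanishes to order three. We have $cN\leq\sigma^2\leq CN$. Indeed, the numerator is at least $\sum_j(\lambda_j-\bar\lambda)^2$, and by Hypothesis \ref{hyp} the first and the last $\lfloor N/(4g^2)\rfloor$ parts of $\lambda$ differ by at least $N/(2g)$.

Schwarz's lemma and (\ref{grad}) give the first bound below. The second follows by setting the coordinates to zero one at a time, the largest first:
\begin{equation}\label{cubic}
|\partial_jf_3(\theta)|\leq CN|\theta|_\infty^2,\qquad|f_3(\theta)|\leq CN\sum_j|\theta_j|^3 .
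\end{equation}

\subsection{A few eigenvalues far from the others}

We show that each eigenvalue which leaves the cluster costs a factor $e^{-cN}$, relative to the value of $\chi$ at the remaining complex eigenvalues.

\begin{prop}\label{several}
For every small enough $\beta>0$ there are $\delta,c_2>0$ such that the following holds. Let $m\leq\delta N$, and let $z'\in\mathbb C^m$, $z''\in\mathbb C^{N-m}$ and $y\in\mathbb R^m$ satisfy
\[
|z'|_\infty\leq\delta,\qquad|z''|_\infty\leq2\beta,\qquad|z''|_1\leq\delta N,\qquad\beta\leq|y_b|\leq\pi .
\]
Then $|\chi(z'+y,z'')|\leq e^{-c_2mN}|\chi(z',z'')|$.
\end{prop}

\noindent We begin with a single eigenvalue. Let $\mathbf e=(1,0,\dots,0)$.

\begin{lem}\label{one}
For every small enough $\beta>0$ there are $\beta_1,c_1>0$ such that
\[
|\chi(z+y\mathbf e)|\leq e^{-c_1N}|\chi(z)|
\]
whenever $|z|_\infty\leq2\beta$, $|z_1|\leq\beta_1$, $|z|_1\leq\beta_1N$, and $y$ is real with $\beta\leq|y|\leq\pi$.
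\end{lem}

\begin{proof}
Fix a small $\alpha=\alpha(g)>0$, and suppose first that $\beta\leq|y|\leq\alpha$. The function $\partial_1f$ is symmetric in the last $N-1$ variables. By (\ref{grad}) and Lemma \ref{moments}, setting these variables to zero changes it by $O(\beta_1N)$. So (\ref{taylor}) and (\ref{cubic}) give
\[
\operatorname{Re}\big(f(z+y\mathbf e)-f(z)\big)\leq-\frac{\sigma^2y^2}4+CN|y|^3+C\beta_1N|y|\leq-cN\beta^2,
\]
provided that $\alpha$ and $\beta_1/\beta$ are small.

Suppose now that $\alpha\leq|y|\leq\pi$. Let $\phi_q(t)=\sum_{r=0}^qe^{(r-q/2)t}$. Apply the branching rule twice and sum over the intermediate signature. Its $j$-th part ranges freely over an interval of some length $q_j=q_j(\eta)\leq\lambda_j-\lambda_{j+1}\leq g-1$, and we obtain
\begin{equation}\label{branch}
s_\lambda(e^{a+t/2},e^{a-t/2},x_3,\dots,x_N)=\sum_\eta s_\eta(x_3,\dots,x_N)\,e^{a(|\lambda|-|\eta|)}\prod_{j=1}^{N-1}\phi_{q_j}(t).
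\end{equation}
For $q\geq1$ and our values of $y$ we have $|\phi_q(iy)|<\phi_q(0)$. By compactness, for every small enough $\gamma>0$ there is $\alpha_0\in(0,\gamma^2)$ such that
\[
|\phi_q(t+iy)|\leq\phi_q(i\gamma)\qquad\text{for }0\leq q\leq g-1,\quad t\in[-2\alpha_0,2\alpha_0].
\]
Let $z$ be purely imaginary with $|z|_\infty\leq\alpha_0$, so that all the $e^{iz_j}$ are positive. Then (\ref{branch}) gives $|\chi(z+y\mathbf e)|\leq|\chi(z^*)|$, where $z^*$ is obtained from $z$ by replacing $z_1$ and $z_2$ by $(z_1+z_2\pm\gamma)/2$. By (\ref{taylor}) and (\ref{cubic}),
\[
\operatorname{Re}\big(f(z^*)-f(z)\big)\leq-\sigma^2\gamma^2/4+CN\gamma^3.
\]
Fixing $\gamma$ small, we get $|\chi(z+y\mathbf e)|\leq e^{-cN}|\chi(z)|$ for these $z$.

For a general $z$ with $|z|_\infty\leq2\beta\leq\alpha_0/2$, consider on the closed unit disc
\[
\Upsilon(v)=\frac{\chi(z(v)+y\mathbf e)}{\chi(z(v))},\qquad z(v)=i\operatorname{Im}z+\frac{\alpha_0v}{4\beta}\operatorname{Re}z .
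\]
We have just shown that $|\Upsilon|\leq e^{-cN}$ on the imaginary diameter. We also have $|\Upsilon|\leq e^{CN}$ on the whole disc. Indeed $s_\lambda$ has at most $gN$ roots in its first variable, and they are at distance at least $c$ from $e^{iz_1(v)}$. The two-constants theorem in the right half-disc gives
\[
\log|\Upsilon(4\beta/\alpha_0)|\leq-cN+CN\beta/\alpha_0.
\]
Since $z(4\beta/\alpha_0)=z$, this proves the lemma for small $\beta$.
\end{proof}

The passage to several eigenvalues uses a determinant of one-variable ratios. Formulas of this type were used by V. Gorin and G. Panova \cite{GP} when the other variables equal $1$.

\begin{proof}[Proof of Proposition \ref{several}]
For $v\in\mathbb C^m$ put $D(v)=\Delta(v)\,s_\lambda(v,e^{iz''})$. Let $u^{a\to t}$ denote the vector $u$ with its $a$-th entry replaced by $t$. Then
\begin{equation}\label{plucker}
D(v)\,D(u)^{m-1}=\det\big[D(u^{a\to v_b})\big]_{a,b=1}^m .
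\end{equation}
For the alternant $\det(z_i^{l_j})$ in place of $D$, this is Cramer's rule applied to the rows that change. The factors by which $D$ differs from the alternant cancel from the two sides when the points are distinct, and the general case follows by continuity.

Let $\delta\leq\delta_1$ be small. Take $u=e^{i\xi}$ and $v=e^{i(y+\xi')}$, where $\xi_a$ and $\xi_a'$ lie on the circle of radius $\delta_1$ around $z'_a$. We have
\[
\frac{\Delta(u^{a\to v_b})}{\Delta(u)}=\prod_{a'\neq a}\frac{v_b-u_{a'}}{u_a-u_{a'}}.
\]
Expanding the determinant in (\ref{plucker}) over permutations $\pi$, we obtain
\[
\Big|\frac{\chi(y+\xi',z'')}{\chi(\xi,z'')}\Big|\leq\frac{C^{m^2}}{|\Delta(u)\Delta(v)|}\max_\pi\prod_{b=1}^m\Big|\frac{\chi(\xi^{\pi(b)\to y_b+\xi'_b},z'')}{\chi(\xi,z'')}\Big| .
\]
By Lemma \ref{one} and (\ref{grad}), each ratio in the product is at most $e^{-c_1N+C\delta_1N}$. Also $|\chi(\xi,z'')|\leq e^{C\delta_1mN}|\chi(z',z'')|$.

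Take logarithms and average over all the circles. The mean of the logarithm of the modulus of each Vandermonde factor is at least $\log(c\delta_1)$. Since $\log|\chi|$ is plurisubharmonic,
\[
\log\Big|\frac{\chi(z'+y,z'')}{\chi(z',z'')}\Big|\leq-c_1mN+C\delta_1mN+Cm^2\log(1/\delta_1).
\]
We choose $\delta_1$, and then $\delta$, so that the right side is at most $-c_1mN/2$.
\end{proof}

\noindent From now on $\beta=\beta(g)$ is fixed. It is small enough for Proposition \ref{several}, and for the cubic terms to be absorbed by the quadratic ones in the two arguments below where this is needed.

\subsection{Eigenvalues that do not cluster}

We say that $\theta\in\mathbb R^N$ is \emph{$\delta'$-clustered} if all but at most $\delta'N$ of its coordinates are within $\delta'$ of one point of $\mathbb R/2\pi\mathbb Z$.

\begin{prop}\label{spread}
For every $\delta'\in(0,1)$ there is $c_3>0$ such that, for $N$ large enough, $|\chi(\theta)|\leq e^{-c_3N^2}$ whenever $\theta\in\mathbb R^N$ is not $\delta'$-clustered.
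\end{prop}

\begin{proof}
Let $h>0$ be small and $q=\lfloor h^2N\rfloor$. The constants $c,C$ below do not depend on $h$. For $y\in[-\pi,\pi]^q$ and $t\in[-h,h]^q$ we have
\[
|\chi(y-it,0)|\leq\exp\big(Cq^2-cN|y|_2^2\big).
\]
To see this, use Proposition \ref{several} to set to zero the $y_a$ with $|y_a|>\beta$. Then apply (\ref{taylor}) and (\ref{cubic}), noting that $N|t|_2^2\leq2q^2$. Moreover
\[
|\Delta(e^{t+iy})|\leq(Ch)^{\binom q2}\prod_a(1+|y_a|/h)^q,\qquad\frac{q|y_a|}h-cNy_a^2\leq Cq .
\]
Hence
\begin{equation}\label{atone}
|\chi(y-it,0)\,\Delta(e^{t+iy})|\leq C^{q^2}h^{\binom q2}.
\end{equation}

We next replace the last $N-q$ angles by arbitrary real ones. For $v\in\mathbb C^q$,
\[
s_\lambda(v,z)\Delta(v)=\sum_\eta s_{\lambda/\eta}(z)\det\big(v_a^{\eta_b+q-b}\big).
\]
This polynomial in $v$ has at most $(gN)^q$ monomials, and each coefficient is $\pm s_{\lambda/\eta}(z)$ for a single $\eta$. If all $|z_l|=1$, its modulus is at most its modulus at $z=(1,\dots,1)$. We bound the latter by Cauchy's inequality on the torus $|v_a|=e^{t_a}$ and by (\ref{atone}). This gives
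\begin{equation}\label{anywhere}
|\chi(\xi,\theta'')\,\Delta(e^{i\xi})|\leq(gN)^q\,C^{q^2}h^{\binom q2}\qquad\text{for }|\operatorname{Im}\xi|_\infty\leq h,\quad\theta''\in\mathbb R^{N-q}.
\end{equation}

If $\theta$ is not $\delta'$-clustered, a proportion at least $\delta'$ of its pairs of coordinates are at distance more than $\delta'$. By averaging, the same holds within some set of $q$ coordinates, which we take to be the first ones. Assume $h\leq\delta'/4$, and average the logarithm of (\ref{anywhere}) over the circles $|\xi_a-\theta_a|=h$. The mean of $\log|e^{i\xi_a}-e^{i\xi_b}|$ is at least $\log(c\delta')$ for the distant pairs, and at least $\log(ch)$ for the others. By plurisubharmonicity,
\[
\log|\chi(\theta)|\leq q\log(gN)+Cq^2+\delta'\binom q2\log\frac h{\delta'} .
\]
This is at most $-q^2$ once $h$ is small and $N$ is large.
\end{proof}

\section{Multiplicities in the Tensor Product}

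We now write $c_\nu$ as an integral of the type studied in Section 2, and prove Theorem \ref{main}. Let $\Phi=\prod_a\chi_{\lambda^a}$. Since $\sum_a\bar\lambda^a=\bar\nu$, orthogonality of characters gives
\begin{equation}\label{weyl}
c_\nu=\frac{d_\nu\prod_ad_{\lambda^a}}{N!\,(2\pi)^N}\int_{[-\pi,\pi]^N}\mathcal J(\theta)\,d\theta,\qquad\mathcal J(\theta)=\Phi(\theta)\,\chi_\nu(-\theta)\,|\Delta(e^{i\theta})|^2 .
\end{equation}
The function $\mathcal J$ is $2\pi$-periodic in each variable and invariant under a common shift of the variables. On real points, Hadamard's inequality gives $|\mathcal J|\leq N^N|\Phi|\leq N^N$. Note also that $\Sigma=\sum_a\sigma_a^2+N/12$, where $\sigma_a^2$ is the number in (\ref{taylor}) for $\lambda^a$. So $ckN\leq\Sigma\leq CkN$.

\medskip\noindent\emph{Fixing the center of the cluster.} Let $\delta_2>0$ be small compared with $\beta$, $\delta$ and $c_2$. Let $\mathcal C$ be the set of $\theta$ with at most $\delta_2N$ coordinates at distance more than $\delta_2$ from $2\pi\mathbb Z$. With the triangle wave $\tw(y)=\arcsin(\sin y)$, define
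\[
\omega(\theta)=\mathbf 1_{\mathcal C}(\theta)\,\Big(\frac1N\sum_j\tw'(\theta_j)\Big)\exp\Big(-\frac\Sigma{2N}\Big(\sum_j\tw(\theta_j)\Big)^2\Big)\in[0,1].
\]
Let $\bar\omega$ be the mean of $\omega$ over the common shifts $\theta_j\mapsto\theta_j+\alpha$, $\alpha\in[-\pi,\pi]$. By invariance, $\int\mathcal J\omega=\int\mathcal J\bar\omega$.

Put $\delta'=\delta_2/20$ and suppose that $\theta$ is $\delta'$-clustered. After a shift, the cluster is around $0$. Then $\theta+\alpha$ belongs to $\mathcal C$ when $|\alpha|\leq\delta_2/2$, and does not when $2\delta_2<|\alpha|\leq\pi$. The function $T(\alpha)=\sum_j\tw(\theta_j+\alpha)$ is increasing on $[-2\delta_2,2\delta_2]$, and $\pm T(\pm\delta_2/2)\geq\delta_2N/4$. Taking $T$ as the variable of integration, we get
\[
\bar\omega(\theta)=(2\pi N\Sigma)^{-1/2}\big(1+O(e^{-ckN^2})\big).
\]
If $\theta$ is not $\delta'$-clustered, then $|\Phi(\theta)|\leq e^{-c_3kN^2}$ by Proposition \ref{spread}. Therefore
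\begin{equation}\label{gauge}
\int\mathcal J\,d\theta=\sqrt{2\pi N\Sigma}\int\mathcal J\omega\,d\theta+O(e^{-ckN^2}).
\end{equation}

\medskip\noindent\emph{The matrix integral.} Let $r=K\varepsilon$, where the large constant $K$ is chosen below, and assume that $\varepsilon_0$ is so small that $4r<\delta_2$. Put
\[
F_0=\Phi\,j\,\omega\,\mathbf 1_{[-\pi,\pi]^N},\qquad F(z)=F_0(rz),\qquad\Lambda=\Sigma r^2,\qquad B=\frac n{\Sigma r}.
\]
We extend $F_0$ holomorphically in each variable to the disc $|\theta_j|\leq4r$, on which $\tw(\theta_j)=\theta_j$. Then $F$ is piecewise holomorphic. By (\ref{kirillov}) we have $\mathcal J\omega=F_0(\theta)\,I_n(-i\theta)\,\Delta(\theta)^2$ on $[-\pi,\pi]^N$. Integrating over the eigenvectors in $\cI(F)$ and using Mehta's integral \cite{AGZ}, we get
\begin{equation}\label{tomatrix}
\int\mathcal J\omega\,d\theta=\mathcal Z\,\cI(F),\qquad\mathcal Z=\int_{\mathbb R^N}\Delta(\theta)^2e^{-\Sigma|\theta|_2^2/2}d\theta=\frac{(2\pi)^{N/2}\prod_{l=1}^Nl!}{\Sigma^{N^2/2}} .
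\end{equation}

We check Hypothesis \ref{hypF}. Let $\Theta_*=\sum_{d\geq3}\Theta_d$. If $|\theta|_\infty\leq\beta$ and the indicator of $\mathcal C$ equals $1$, the quadratic terms of $\log(\Phi j)$ and of $\log\omega$ combine to give
\begin{equation}\label{inner}
F_0(\theta)=\exp\Big(-\frac\Sigma2\sum_j\theta_j^2+\Theta_*(i\theta)\Big).
\end{equation}
The bounds (\ref{cubic}) hold for each factor, and also for $\log j$. So on a polydisc whose radius depends only on $g$,
\begin{equation}\label{Thetabound}
|\partial_j\Theta_*(\theta)|\leq C\Sigma|\theta|_\infty^2,\qquad|\Theta_*(\theta)|\leq C\Sigma N|\theta|_\infty^3 .
\end{equation}

To prove (iii), let each coordinate of $\theta$ be either complex of modulus at most $4r$, or real of modulus larger than $4r$. We may assume $F_0(\theta)\neq0$, so that $|\theta|_1\leq5\delta_2N$. We first set to zero the $m\leq\delta_2N$ coordinates of modulus larger than $\beta$, and call the result $\theta^0$. Proposition \ref{several} gives
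\[
|\Phi(\theta)|\leq e^{-c_2kmN}|\Phi(\theta^0)|.
\]
At most $mN$ factors of $j$ change. They are bounded above at $\theta$ and bounded below at $\theta^0$, so $|j(\theta)|\leq e^{CmN}|j(\theta^0)|$. The sum $\sum_j\tw(\theta_j)$ is $O(\delta_2N)$ and changes by $O(m)$, so $|\omega(\theta)|\leq e^{C\delta_2kmN}|\omega(\theta^0)|$. For $\delta_2$ small and $k$ large we obtain
\[
|F_0(\theta)|\leq e^{-c_2kmN/2}|F_0(\theta^0)|.
\]
We then set to zero the remaining real coordinates of modulus larger than $4r$, one at a time and the largest first. By (\ref{inner}) and (\ref{Thetabound}), a coordinate $y$ contributes a factor at most
\[
\exp\big(-\Sigma y^2/2+C\Sigma|y|^3\big)\leq e^{-\Sigma y^2/4}.
\]
This proves (iii) with a constant $c_*$ which depends only on $g$, and not on $r$.

Fix the corresponding $\kappa$. We have $\Lambda\geq cK^2N$ and $\norm B\leq C/K$, so (i) holds for a large $K=K(g)$. Then $\Lambda$ is comparable to $L$. By (\ref{Thetabound}), the function $\Psi(z)=\Theta_*(irz)$ is bounded by $C\Lambda NrS^3$ on $\{|z|_\infty<100S\}$, as long as $rS$ is small. So the assumption of Proposition \ref{matrix} holds with $S=c/\varepsilon$, and $S\geq2$ for small $\varepsilon_0$. By Schwarz's lemma this assumption implies (ii).

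\medskip\noindent\emph{End of the proof of Theorem \ref{main}.} After rescaling, $\Lambda\Tr B^2=|n|_2^2/\Sigma$, and the coefficients $\cE_j$ of Proposition \ref{matrix} are those of (\ref{edge}). Hence
\[
\cI(F)=\exp\Big(-\frac{|n|_2^2}{2\Sigma}+\sum_{j=1}^J\cE_j(n)+O\big(NL(C\varepsilon)^{J+1}+e^{-cL}\big)\Big).
\]
The proposition also gives $|\cI(F)|\geq e^{-C\varepsilon^2kN^2}$, and we have $\mathcal Z\geq(Ck)^{-N^2/2}$. Since $\varepsilon\leq\varepsilon_0$ and $k\geq\varepsilon_0^{-2}$, the error in (\ref{gauge}) is a relative error $O(e^{-ckN^2/2})$ once $\varepsilon_0$ is small.

Combine (\ref{weyl}), (\ref{gauge}) and (\ref{tomatrix}) with Weyl's formula $d_\nu\prod_{l<N}l!=\Delta(n)$. We obtain (\ref{formula}) with a possibly complex $R_J$. In particular the nonnegative integer $c_\nu$ is not zero. The $\cE_j$ are real, by the symmetry $G\mapsto-G$ in (\ref{edge}), so we may replace $R_J$ by its real part. \qed

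\begin{proof}[Proof of Corollary \ref{gas}]
We have $\mathbb P(\nu)=c_\nu d_\nu/\prod_ad_{\lambda^a}$, and $d_\nu$ is proportional to $\Delta(n)$. Take $k_0\geq4\varepsilon_0^{-2}$. By Theorem \ref{main}, on the set $\{|n|_\infty\leq\varepsilon_0kN/2\}$ the law $\mathbb P$ is proportional to the stated weight, up to a factor $1+O(N^{-A})$. It remains to bound the probability of the complement.

For small $t>0$, (\ref{taylor}) and (\ref{cubic}) give
\[
\sum_\nu\mathbb P(\nu)\,\chi_\nu(-it\mathbf e)=\Phi(-it\mathbf e)\leq e^{CkNt^2}.
\]
Keep only the term $(\nu_2,\dots,\nu_N)$ in the branching rule for $s_\nu$. For $c_\nu\neq0$ this yields
\[
\chi_\nu(-it\mathbf e)\geq e^{t(\nu_1-\bar\nu)}\prod_{j=2}^N\frac{j-1}{n_1-n_j}\geq(Ck)^{-N}e^{t(\nu_1-\bar\nu)} .
\]
By Markov's inequality,
\[
\mathbb P\big(\nu_1-\bar\nu>\varepsilon_0kN/4\big)\leq(Ck)^Ne^{-kN(t\varepsilon_0/4-Ct^2)}.
\]
This is at most $e^{-ckN}$ for $t$ small and $k_0$ large. The dual representations give the same bound for $\bar\nu-\nu_N$. Finally $|n|_\infty\leq\max_j|\nu_j-\bar\nu|+N/2$.
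\end{proof}

\begin{proof}[Proof of Corollary \ref{algo}]
For $N$ below a constant, $c_\nu$ can be computed exactly in time polynomial in $k$ by multiplying the characters. Otherwise take $J=\lceil C\log(2L/\eta)\rceil$ with $C$ large. Since $L\geq N$ and $\eta\geq e^{-\sqrt N}$, this value is allowed in Theorem \ref{main}, and it gives $|R_J|\leq\eta/10$.

To compute $\cE_1,\dots,\cE_J$, we work with polynomials of degree at most $3J$ in the traces $\Tr T^p$. Their space is spanned by $e^{O(\sqrt J)}$ monomials, indexed by partitions. Formula (\ref{charexp}) gives $\Theta_3,\dots,\Theta_{J+2}$ in these monomials, and then the exponential in (\ref{edge}) up to order $s^J$.

The Gaussian expectation is the action of $\exp(-\nabla^2/2\Sigma)$, followed by evaluation at $T=n/\Sigma$. Here $\nabla^2$ is the Laplacian on Hermitian matrices. It lowers the degree by two, and is determined by
\[
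\nabla^2\Tr T^p=p\sum_{a+b=p-2}\Tr T^a\Tr T^b,\qquad\nabla\Tr T^p\cdot\nabla\Tr T^q=pq\Tr T^{p+q-2}.
\]
All these operations are exact, on rational numbers whose length is polynomial in $N$, $k$ and $J$. The total time is $e^{O(\sqrt J)}(Nk)^{O(1)}$, which is polynomial in $N$, $k$ and $1/\eta$. The remaining factors in (\ref{formula}) are elementary.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGZ} G. W. Anderson, A. Guionnet and O. Zeitouni. \emph{An Introduction to Random Matrices}. Cambridge University Press, 2010.
\bibitem{Bar} A. Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.
\bibitem{Bek} F. Bekerman. Transport maps for $\beta$-matrix models in the multi-cut regime. \emph{Random Matrices Theory Appl.} 7, 2018.
\bibitem{BFG} F. Bekerman, A. Figalli and A. Guionnet. Transport maps for $\beta$-matrix models and universality. \emph{Comm. Math. Phys.} 338, 2015.
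\bibitem{BGH} S. Belinschi, A. Guionnet and J. Huang. Large deviation principles via spherical integrals. \emph{Probab. Math. Phys.} 3, 2022.
\bibitem{Bi93} P. Biane. Estimation asymptotique des multiplicit\'es dans les puissances tensorielles d'un $\mathfrak g$-module. \emph{C. R. Acad. Sci. Paris} 316, 1993.
\bibitem{Bi95} P. Biane. Representations of unitary groups and free convolution. \emph{Publ. RIMS} 31, 1995.
\bibitem{BL} S. G. Bobkov and M. Ledoux. From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities. \emph{Geom. Funct. Anal.} 10, 2000.
\bibitem{BG15} A. Bufetov and V. Gorin. Representations of classical Lie groups and quantized free convolution. \emph{Geom. Funct. Anal.} 25, 2015.
\bibitem{BG18} A. Bufetov and V. Gorin. Fluctuations of particle systems determined by Schur generating functions. \emph{Adv. Math.} 338, 2018.
\bibitem{CNS} B. Collins, J. Novak and P. \'Sniady. Semiclassical asymptotics of $GL_N(\mathbb C)$ tensor products and quantum random matrices. arXiv:1611.01892.
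\bibitem{Fei} E. Feigin. Large tensor products and Littlewood--Richardson coefficients. arXiv:1902.01154.
\bibitem{GP} V. Gorin and G. Panova. Asymptotics of symmetric polynomials with applications to statistical mechanics and representation theory. \emph{Ann. Probab.} 43, 2015.
\bibitem{GKL} A. Guionnet, K. K. Kozlowski and A. Little. Asymptotic expansion of the partition function for $\beta$-ensembles with complex potentials. Preprint, 2024.
\bibitem{GS} A. Guionnet and D. Shlyakhtenko. Free monotone transport. \emph{Invent. Math.} 197, 2014.
\bibitem{Mac} I. G. Macdonald. \emph{Symmetric Functions and Hall Polynomials}. Second edition, Oxford University Press, 1995.
\bibitem{Nar} H. Narayanan. On the complexity of computing Kostka numbers and Littlewood--Richardson coefficients. \emph{J. Algebraic Combin.} 24, 2006.
\bibitem{NS} H. Narayanan and S. Sheffield. Large deviations for random hives and the spectrum of the sum of two random matrices. \emph{Ann. Probab.} 52, 2024.
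\bibitem{Nov} J. Novak. On the complex asymptotics of the HCIZ and BGW integrals. Preprint, 2020.
\bibitem{Pan} G. Panova. Complexity and asymptotics of structure constants. arXiv:2305.02553.
\bibitem{PS} A. P. Polychronakos and K. Sfetsos. Phase transitions in the decomposition of $SU(N)$ representations. arXiv:2310.16887.
\bibitem{PR} O. Postnova and N. Reshetikhin. On multiplicities of irreducibles in large tensor product of representations of simple Lie algebras. arXiv:1812.11236.
\bibitem{Sch} I. J. Schoenberg. Extensions of theorems of Descartes and Laguerre to the complex domain. \emph{Duke Math. J.} 2, 1936.
\bibitem{Shc} M. Shcherbina. Change of variables as a method to study general $\beta$-models: bulk universality. \emph{J. Math. Phys.} 55, 2014.
\bibitem{ST} M. Stolz and T. Tate. Asymptotics of matrix integrals and tensor invariants of compact Lie groups. arXiv:math/0610720.
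\bibitem{TZ} T. Tate and S. Zelditch. Lattice path combinatorics and asymptotics of multiplicities of weights in tensor powers. \emph{J. Funct. Anal.} 217, 2004.
\end{thebibliography}

\end{document}
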